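\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{situation}[subsection]{Situation}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\tors}{\mathrm{tors}}
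\newcommand{\Xb}{\overline{X}}
\newcommand{\Xt}{\widetilde{X}}
\newcommand{\xt}{\tilde{x}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rank}

\begin{document}

\title{Higgs fields and torsion in the cohomology of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hodge--Tate Higgs field of a $p$-adic tower of varieties controls the torsion of its cohomology at all primes different from $p$. For a Shimura variety of any type, compact or not, we prove that the regular characters of deep congruence subgroups at $p$ do not occur below the middle degree in homology with coefficients in $\ZZ[1/p]$. We deduce that, for an arithmetic group of Hermitian type and an integer $M$ with at least two distinct prime factors, the torsion in the homology of the principal congruence subgroup of level $M^n$ grows subexponentially in the index, in every degree and with a power saving. This is the behaviour predicted by Bergeron and Venkatesh.
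\end{abstract}
\maketitle

\setcounter{section}{-1}

\section{Introduction}

One of the aims of integral $p$-adic Hodge theory \cite{BMS,BS} is to understand the torsion in the cohomology of algebraic varieties by means of differential forms. For cohomology with coefficients, Tian \cite[Theorems 4.12, 4.14 and 5.3]{Ti} proved that a reduced prismatic crystal is locally a Higgs module, that its cohomology is computed by the Higgs complex, and that this cohomology satisfies Poincar\'e duality. A Higgs complex is a Koszul complex, so it is exact wherever one component of the Higgs field is invertible. This suggests a strategy for proving vanishing theorems. The cohomology should be carried by the locus where the Higgs field degenerates; if that locus lies in an affine variety, the cohomology should vanish above the middle degree, and by duality also below it.

Prismatic crystals only see the torsion at $p$. In this article we carry out the strategy for the torsion at \emph{all the other primes at once}, still using the Higgs field at the single prime $p$. Uniformity in the prime of the coefficients is what one needs to estimate the order of a torsion group. Bergeron and Venkatesh \cite[Conjecture 1.3]{BV} conjectured that, along a tower of congruence subgroups of a cocompact arithmetic group, this order is subexponential in the index unless the fundamental rank is one. For groups of Hermitian type the fundamental rank is zero.

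We now describe the results. Let $X$ be a Shimura variety of dimension $d$, and let $X_n\to X$ be its tower of principal levels at $p$, with Galois group $G$. A character of an abelian quotient $G_m/G_n$ of congruence subgroups is given by a linear form $\xi$ on the Lie algebra of $G$. Our first main result (Theorem~\ref{T:vanishing}) says that, unless $\xi$ is $p$-adically very close to a fixed hypersurface, this character does not occur in $H^i_c(X_n,\overline\FF_\ell)$ for any $i>d$ and any $\ell\neq p$. No moduli interpretation and no hypothesis on the reduction at $p$ are used.

Our second main result (Theorem~\ref{T:growth} and Corollary~\ref{C:growth}) concerns the principal congruence subgroups $\Gamma(N)$ of a simply connected group over $\QQ$ of Hermitian type. If $M$ has at least two distinct prime factors, there is $\varepsilon>0$ such that
\[
\log\big|H_i(\Gamma(M^n),\ZZ)_{\tors}\big|=O\big([\Gamma(1):\Gamma(M^n)]^{1-\varepsilon}\big)\qquad\text{for all } i.
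\]
The same bound holds for the Betti numbers in degrees $i\neq d$, uniformly in the field of coefficients. This applies to cocompact and non-cocompact groups alike, for instance to $\mathrm{Sp}_{2g}(\ZZ)$, to spin groups of signature $(2,n)$, and to the Hermitian forms of $E_6$ and $E_7$.

The closest earlier result on torsion growth is due to Abert--Bergeron--Fr\k{a}czyk--Gaboriau \cite{ABFG}. They treat much more general groups and sequences of subgroups, but for arithmetic groups their degrees are smaller than the $\QQ$-rank. Vanishing theorems for the torsion cohomology of Shimura varieties go back to Caraiani--Scholze \cite{CS}, and were extended in \cite{HL,YZ} among other works. Those theorems concern varieties of abelian type, and their genericity condition bears on a Hecke eigensystem modulo $\ell$. Ours is independent of $\ell$, and it is defined by an idempotent in the group ring of a finite $p$-group.

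The theorems of \cite{Ti} serve as a model but are not used in the proofs. The main external inputs are the computation of the Higgs field of a Shimura variety by Rodr\'iguez Camargo \cite{RC2}, which rests on \cite{DLLZ}, and a semiampleness theorem of Witaszek \cite{Wi}. Several ideas are also borrowed. The use of a small neighbourhood of the diagonal, on whose fibres a wild cover becomes linear, comes from the ramification theory of Abbes--Saito \cite{AS}. The sections constructed in Section~\ref{S:affine} are a variant of Scholze's fake Hasse invariants \cite{Sc2}. The role of the zeros of a generic $1$-form is the same as in the generic vanishing theorem of Green--Lazarsfeld \cite{GL}.

Section~\ref{S:discs} collects what we need about torsors on polydiscs and their Higgs fields. In Section~\ref{S:main} we fix the setting and state the main theorems. In Section~\ref{S:local} we show that the cohomology of a local system is carried by the points around which it fails to be acyclic on a small polydisc. In Section~\ref{S:affine} we place these points in an affine open subset and finish the proof of the vanishing theorem. Section~\ref{S:duality} combines it with Poincar\'e duality to bound the torsion.

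We do not prove the whole conjecture of Bergeron--Venkatesh for Hermitian groups. We consider only constant coefficients, we obtain nothing for squarefree levels, and for the levels $p^n$ our bound leaves out the $p$-primary torsion.

\subsection{Notation}\label{S:notation}
We fix a prime $p$ and an isomorphism $\overline\QQ_p\cong\mathbb C$. Let $C$ be the completion of $\overline\QQ_p$. The symbol $C'$ denotes a complete algebraically closed extension of $C$, with valuation $v$ normalized by $v(p)=1$. Analytic spaces and their \'etale cohomology are those of Berkovich \cite{Be}, unless we speak of adic spaces. We choose compatible roots of unity and omit Tate twists. The letter $\Lambda$ denotes a finite field of characteristic $\ell\neq p$.

Let $G$ be a closed subgroup of $1+p^2M_r(\ZZ_p)$, and put $G_n=G\cap(1+p^nM_r(\ZZ_p))$. Let $\fg\subset M_r(\QQ_p)$ be its Lie algebra, $\fg_0=\fg\cap M_r(\ZZ_p)$ and $\fg_0^\vee=\Hom(\fg_0,\ZZ_p)$. For $m$ large, the logarithm is a bijection $G_m\to p^m\fg_0$. If moreover $m<n<2m$, the map $g\mapsto (g-1)/p^m$ therefore induces an isomorphism of groups
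\begin{equation}\label{E:abelian}
G_m/G_n\cong\fg_0/p^{n-m}\fg_0 .
\end{equation}
As $\fg_0$ is saturated in $M_r(\ZZ_p)$, every $\xi\in\fg_0^\vee$ extends to a linear form $M_r(\ZZ_p)\to\ZZ_p$. We denote any such extension by $\xi$ as well.

\section{Preliminaries on polydiscs}\label{S:discs}

For an integer $h\geqslant0$, let $B(h)$ (resp.\ $B^\circ(h)$) be the polydisc over $C'$ defined by $v(z_i)\geqslant h$ (resp.\ $v(z_i)>h$) for $1\leqslant i\leqslant d$. The Picard group of $B(0)$ is trivial. Hence every $\mu_N$-torsor on $B(0)$ is obtained by extracting an $N$-th root of a unit
\begin{equation}\label{E:unit}
u=1+\sum_{I\neq0}a_Iz^I,\qquad v(a_I)>0 .
\end{equation}

\begin{lemma}\label{L:split}
\begin{enumerate}
\item A torsor on $B(0)$ under a finite solvable group of order prime to $p$ is trivial.
\item A torsor on $B(0)$ under a finite abelian group killed by $p^k$ is trivial on $B(k+2)$.
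\item Let $m\geqslant2$ and $j\geqslant m+2\log_2m$. The restriction to $B(j)$ of a pro-finite-\'etale $G$-torsor on $B(0)$ has monodromy in $G_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the binomial series, the unit \eqref{E:unit} is an $N$-th power for every $N$ prime to $p$. This gives (1) by d\'evissage. A function congruent to $1$ modulo $p^{k+2}$ is a $p^k$-th power, which gives (2). For (3), choose $2=m_0<\dots<m_t=m$ with $m_{i+1}\leqslant2m_i$ and $t\leqslant\log_2m$. The group $G_{m_i}/G_{m_{i+1}}$ is abelian and killed by $p^{m_{i+1}-m_i}$. Applying (2) $t$ times, we find that the monodromy on $B(m-2+2t)$ lies in $G_m$.
\end{proof}

\begin{lemma}\label{L:acyclic}
Let $Y\to B(0)$ be a $\ZZ/p^k$-torsor, and let $\cL$ be the local system of rank one attached to $Y$ and to an injective character $\psi\colon\ZZ/p^k\to\Lambda^\times$. Let $2h\geqslant k+2$. Then either $Y$ is trivial over $B^\circ(h)$, or $R\Gamma_c(B^\circ(h),\cL)=0$.
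\end{lemma}

\begin{proof}
Let $u$ be a unit as in \eqref{E:unit} defining $Y$, and let $\lambda(z)$ be its linear part. On $B(h)$ the quotient $u/(1+\lambda)$ is congruent to $1$ modulo $p^{2h}$, so it is a $p^k$-th power. We may thus replace $u$ by $1+\lambda$, and assume $\lambda\neq0$. After a change of coordinates in $\mathrm{GL}_d(\cO_{C'})$, the form $\lambda$ is a multiple of $z_1$.

The inverse image of an open disc under $y\mapsto y^{p^k}$ is a finite disjoint union of open discs. Hence $Y|_{B^\circ(h)}$ is a disjoint union of open polydiscs. Its cohomology with compact support is concentrated in degree $2d$, where it is the permutation representation of $\ZZ/p^k$ on the set of connected components. An injective character occurs in this representation only if the stabilizer of a component is trivial, that is, only if the torsor is trivial.
\end{proof}

\subsection{The Higgs field}\label{S:Higgs}
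Let $Y$ be a smooth rigid space over $C'$ and $\widetilde Y\to Y$ a pro-finite-\'etale $G$-torsor. Its \emph{Higgs field}, or geometric Sen operator, is a linear map
\[
\theta\colon T_Y\otimes\widehat\cO_{\widetilde Y}\to\fg\otimes_{\QQ_p}\widehat\cO_{\widetilde Y},
\]
compatible with pullback and with extension of the base field \cite{RC1}. It is constructed on toric charts as in \cite{Fa}. We recall the construction for the circle, keeping track of the constants.

Let $R=\cO_{C'}\langle T^{\pm1}\rangle$ and $R_\infty=\cO_{C'}\langle T^{\pm1/p^\infty}\rangle$. Let $\overline R$ be the $p$-completed normalization of $R$ in the universal pro-finite-\'etale cover of $R[1/p]$, and let $\Pi$ be its Galois group. The action on $R_\infty$ defines a surjection $\kappa\colon\Pi\to\ZZ_p$. Let $H$ be its kernel, and choose $\gamma$ with $\kappa(\gamma)=1$. We use two standard facts \cite[Lemmas 4.10 and 5.5]{Sc1}.
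\begin{itemize}
\item[(a)] The group $H^1(H,\overline R/p^n)$ and the cokernel of $R_\infty/p^n\hookrightarrow(\overline R/p^n)^H$ are killed by $p$, and $\overline R^H=R_\infty$.
\item[(b)] There is a $\gamma$-stable decomposition $R_\infty=R\oplus R'$ with $pR'\subset(\gamma-1)R'$.
\end{itemize}
Let $\rho\colon\Pi\to G_m$ be a continuous homomorphism with $m\geqslant5$, viewed as a cocycle with values in $\mathrm{GL}_r(\overline R)$. Suppose that a cocycle of $H$ is congruent to $1$ modulo $p^s$ with $s\geqslant3$. By (a), a change of basis congruent to $1$ modulo $p^{s-1}$ makes it congruent to $1$ modulo $p^{s+1}$. In the limit, $\rho$ is transformed into a cocycle of $\Pi/H$ with values in $1+p^{m-1}M_r(R_\infty)$. In the same way, (b) allows us to remove the $R'$-component of its value at $\gamma$. We obtain
\begin{equation}\label{E:decompletion}
\rho(g)=U^{-1}A^{\kappa(g)}g(U),\qquad U\in1+p^{m-2}M_r(\overline R),\quad A\in1+p^{m-2}M_r(R).
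\end{equation}
Up to a sign which depends on conventions, the Higgs field of $\rho$ is
\[
\theta(T\partial_T)=U^{-1}(\log A)U .
\]

\begin{lemma}\label{L:Higgs}
Let $\rho\colon\Pi\to G_m$ be as above, $\xi\in\fg_0^\vee$ and $m\leqslant n\leqslant2m-5$. If $\xi(\rho(g)-1)\in p^n\ZZ_p$ for all $g\in\Pi$, then $\xi(\theta(T\partial_T))\in p^{n-1}\overline R$.
\end{lemma}

\begin{proof}
Modulo $p^{2m-5}$, formula \eqref{E:decompletion} gives
\[
\theta(T\partial_T)\equiv A-1,\qquad\rho(g)-1\equiv\kappa(g)(A-1)+(g-1)(U-1).
\]
Put $b=\xi(A-1)\in R$ and $u=\xi(U-1)\in\overline R$. By assumption, $\kappa(g)b+(g-1)u\equiv0$ modulo $p^n$ for all $g$. In particular $u$ is fixed by $H$ modulo $p^n$. By (a), there is $u'\in R_\infty$ with $pu\equiv u'$ modulo $p^n$. Then $pb+(\gamma-1)u'\in p^nR_\infty$. Projecting to the summand $R$, on which $\gamma$ acts trivially, we get $pb\in p^nR$.
\end{proof}

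\section{Towers of varieties and the main theorems}\label{S:main}

Let $\Xb$ be a smooth projective variety over $\overline\QQ_p$ of pure dimension $d$, and let $D\subset\Xb$ be a simple normal crossings divisor, possibly empty. Put $X=\Xb\smallsetminus D$ and $\omega=\Omega^d_{\Xb}(\log D)$. Consider a pro-finite-\'etale $G$-torsor on $X$. We denote its quotient by $G_n$ by $X_n$, and the normalization of $\Xb$ in $X_n$ by $\Xb_n$. Over $C$, the tower $\Xt=\varprojlim\Xb_n$ is a pro-Kummer-\'etale $G$-torsor, and by \cite{RC1} the Higgs field extends to
\[
\theta\colon T_{\Xb}(-\log D)\otimes\widehat\cO_{\Xt}\to\fg\otimes_{\QQ_p}\widehat\cO_{\Xt}.
\]
For a $C'$-point $\xt$ of $\Xt$, let $y(\xt)\subset\fg\otimes C'$ be the image of $\theta$ at $\xt$.

\begin{situation}\label{Sit}
We make the following assumptions.
\begin{enumerate}
\item The map $\theta$ is injective at every point.
\item There is a closed subvariety $F$ of the Grassmannian of $d$-planes in $\fg\otimes C$, with $\dim F\leqslant d$, such that $y(\xt)\in F(C')$ for all $C'$-points $\xt$.
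\item There is a morphism $f\colon\Xb\to X^*$ to a projective variety, quasi-finite on $X$, such that a positive power of $\omega$ is the pullback of an ample line bundle.
\end{enumerate}
Passing to the Stein factorization, we always assume that $f_*\cO_{\Xb}=\cO_{X^*}$.
\end{situation}

\begin{remark}\label{R:cover}
These assumptions are stable under pullback by a finite \'etale map $X'\to X$. Indeed, the normalization of $\Xb$ in $X'$ is toroidal by Abhyankar's lemma. A projective toroidal resolution \cite{KKMS} gives a simple normal crossings compactification of $X'$ which is log \'etale over $\Xb$. Its logarithmic tangent bundle and its Higgs field are pulled back from $\Xb$. In particular, we may replace $(X,G)$ by $(X_n,G_n)$ for any $n$.
\end{remark}

The following known result provides our examples.

\begin{theorem}[Rodr\'iguez Camargo, Mumford]\label{T:input}
Let $X$ be a connected component of a Shimura variety attached to an adjoint group, of neat level $K^pK_p$. Let $\Xb$ be a smooth projective toroidal compactification with simple normal crossings boundary, and consider the $K_p$-torsor given by the levels at $p$. Then $\theta$ is injective at every point, and $y(\xt)$ is the nilpotent radical of a parabolic subalgebra in the conjugacy class defined by the Hodge cocharacter. Moreover, a positive power of $\omega$ is the pullback of an ample line bundle on the minimal compactification.
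\end{theorem}

The statement on $\theta$ is the computation of the geometric Sen operator through the Hodge--Tate period map \cite[\S5.2]{RC2}, and the statement on $\omega$ is \cite[Proposition 3.4]{Mu}. These parabolic subalgebras form a flag variety of dimension $d$, so the three conditions of Situation~\ref{Sit} hold.

\subsection{Regular characters}\label{S:regular}
Suppose that we are in Situation~\ref{Sit}. The variety of pairs $(\xi,y)\in(\fg\otimes C)^\vee\times F$ with $\xi|_y=0$ has dimension at most $\dim\fg$, and it is proper over $(\fg\otimes C)^\vee$. The $\xi$ over which its fibre is infinite therefore form a closed cone different from the whole space. We fix a nonzero homogeneous polynomial $\Phi$ on $\fg_0^\vee$ of positive degree, with coefficients in $\cO_C$, which vanishes on this cone. There is then an integer $w\geqslant1$ such that
\begin{equation}\label{E:finite}
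\Phi(\xi)\neq0\quad\Longrightarrow\quad\#\{y\in F(C):\xi|_y=0\}\leqslant w .
\end{equation}

For a large integer $n$, put
\[
k=\lfloor n/3\rfloor,\qquad m=n-k,\qquad A_n=G_m/G_n .
\]
By \eqref{E:abelian}, an element $\xi\in\fg_0^\vee$ defines a homomorphism $A_n\to\ZZ/p^k$. Given an injective character $\psi\colon\ZZ/p^k\to\Lambda^\times$, we write $\chi_\xi=\psi\circ\xi$. All characters of $A_n$ are of this form.

\begin{theorem}\label{T:vanishing}
In Situation~\ref{Sit}, there are $0<\delta\leqslant1/7$ and an integer $n_1$ with the following property. Let $X'\to X$ be a torsor under a finite solvable group of order prime to $p$, and put $X'_n=X'\times_XX_n$. Let $n\geqslant n_1$, and let $\xi\in\fg_0^\vee$ satisfy
\begin{equation}\label{E:regular}
v(\Phi(\xi))\leqslant\delta n .
\end{equation}
Then, for every $\Lambda$ and $\psi$ as above, the character $\chi_\xi$ of $A_n$ does not occur in $H^i_c(X'_n,\Lambda)$ for $i>d$.
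\end{theorem}

The proof will be completed in \S\ref{S:end}. The constants $\delta$ and $n_1$ do not depend on $\ell$ or on $X'$. For $n$ large we have $\delta n<k$, so that \eqref{E:regular} depends only on $\xi$ modulo $p^k$. We then call $\chi_\xi$ \emph{regular}.

\subsection{Arithmetic groups}
Let $\bG\subset\mathrm{GL}_r$ be a simply connected semisimple group over $\QQ$, none of whose $\QQ$-simple factors is compact over $\mathbb R$. Assume that the symmetric space $\cD$ of $\bG(\mathbb R)$ is Hermitian, of complex dimension $d\geqslant1$. Put
\[
\Gamma(N)=\bG(\QQ)\cap(1+NM_r(\ZZ)),\qquad I(N)=[\Gamma(1):\Gamma(N)].
\]

\begin{theorem}\label{T:growth}
Let $S$ be a finite set of primes containing $p$. There are constants $c,\varepsilon>0$ such that the following holds for every integer $N$ whose prime factors lie in $S$ and for which $n=v(N)$ is large enough.
\begin{enumerate}
\item For all $i$, one has $\log|H_i(\Gamma(N),\ZZ[1/p])_{\tors}|\leqslant c\,I(N)\,p^{-\varepsilon n}$.
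\item For all $i\neq d$ and all fields $E$ of characteristic different from $p$, one has
\[
\dim_EH_i(\Gamma(N),E)\leqslant c\,I(N)\,p^{-\varepsilon n}.
\]
\end{enumerate}
\end{theorem}

This will be deduced from Theorem~\ref{T:vanishing} in Section~\ref{S:duality}. It has the following consequence for homology with integer coefficients.

\begin{corollary}\label{C:growth}
Let $M$ be an integer with at least two distinct prime factors. There are $c,\varepsilon>0$ such that, for all large $n$,
\[
\log|H_i(\Gamma(M^n),\ZZ)_{\tors}|\leqslant c\,I(M^n)^{1-\varepsilon}\qquad\text{for all } i.
\]
The same bound holds for $\dim_EH_i(\Gamma(M^n),E)$, for all $i\neq d$ and all fields $E$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{T:growth} to two distinct primes $p,p'$ dividing $M$. A finite abelian group $T$ satisfies $|T|\leqslant|T[1/p]|\cdot|T[1/p']|$, and the characteristic of $E$ differs from one of $p$ and $p'$. It remains to note that $I(M^n)\leqslant M^{nr^2}$.
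\end{proof}

\section{Localization of the cohomology}\label{S:local}

In this section we only use the pair $(\Xb,D)$. We write $\jmath\colon X\to\Xb$ for the inclusion, and take analytifications over $C$.

\subsection{Tubes around the diagonal}
Let $D_\alpha$ be the irreducible components of $D$, and let $W$ be the blow-up of $\Xb\times\Xb$ in the product of the ideals of the $D_\alpha\times D_\alpha$. The complement in $W$ of the strict transforms of $D\times\Xb$ and $\Xb\times D$ is the logarithmic product of \cite[\S1.1]{KS}. Both projections from the logarithmic product to $\Xb$ are smooth, and the inverse image of $X$ under either of them is $X\times X$. The diagonal lifts to a section $\Delta$ of both projections, with normal bundle $T_{\Xb}(-\log D)$.

Choose a very ample line bundle on $W$ and sections $f_1,\dots,f_t$ of it which generate the ideal of $\Delta(\Xb)$. Give this bundle the standard metric of a projective embedding, and put $\mathrm{dist}=\max_i\|f_i\|$. This is a continuous function on $W^\an$ which vanishes exactly on the diagonal.

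\begin{lemma}\label{L:tube}
There is an integer $h_0$ such that $\{\mathrm{dist}\leqslant|p|^{h_0}\}$ lies in the logarithmic product and has the following property. For either projection and every $C'$-point $x$ of $\Xb$, its fibre over $x$ is isomorphic to $B(0)$, in such a way that $\mathrm{dist}=|p|^{h_0}\max_i|z_i|$. The vectors $\partial/\partial z_i$ at the origin form an orthonormal basis for a continuous norm on $T_{\Xb}(-\log D)$ which does not depend on $x$ or $C'$.
\end{lemma}

\begin{proof}
Cover $\Xb^\an$ by finitely many affinoids $V$ such that the ideal of $\Delta$ is generated near $\Delta(V)$ by $d$ functions $u=(u_1,\dots,u_d)$. By the inverse function theorem, the projection and $u$ identify a neighbourhood of $\Delta(V)$ in the inverse image of $V$ with the product of $V$ and a small polydisc. After refining the cover and shrinking the polydisc, we may trivialize the line bundle there by a section of norm one.

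Then $(f_i)_i=Lu+O(u^2)$, where $L$ is a matrix of functions on $V$ of rank $d$ everywhere. By compactness, $|Lu|\geqslant c|u|$ for a constant $c>0$. On a smaller polydisc we thus have $\mathrm{dist}=|Lu|$. For $h_0$ large, the part of $\{\mathrm{dist}\leqslant|p|^{h_0}\}$ above $V$ lies in this neighbourhood, again by compactness. Finally, the norm $u\mapsto|L(x)u|$ on $C'^d$ has an orthonormal basis. Its coordinates, divided by $p^{h_0}$, are the required $z_i$.
\end{proof}

For a $C'$-point $x$ of $X$ and $h\geqslant0$, we obtain polydiscs
\[
x\in B_x^\circ(h)\subset B_x(h)\subset X^\an_{C'}
\]
in the fibre of the first projection.

\begin{proposition}\label{P:localization}
Let $\cV$ be a local system of $\Lambda$-vector spaces on $X$, and let $h\geqslant0$. Let $\overline U\subset\Xb$ be Zariski open and $Z\subset\overline U^\an$ be compact. Assume that $R\Gamma_c(B_x^\circ(h),\cV)=0$ for every $C'$-point $x$ of $X$ whose image does not lie in $Z$. Then the restriction map
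\[
H^i_c(X,\cV)=H^i(\Xb,\jmath_!\cV)\to H^i(\overline U,\jmath_!\cV)
\]
is injective for all $i$.
\end{proposition}

\begin{proof}
We use base change and the projection formula for direct images with compact support, Poincar\'e duality, and the comparison with algebraic \'etale cohomology \cite[\S\S5.3, 7.1--7.5]{Be}. By the last of these, we may work on the analytifications.

Let $\mathcal T$ be the open subset $\{\mathrm{dist}<|p|^{h_0+h}\}$ of $(X\times X)^\an$, with projections $\pi_1,\pi_2\colon\mathcal T\to X^\an$. They are smooth, and their geometric fibres are open polydiscs by Lemma~\ref{L:tube}. Hence both trace maps $R\pi_{i!}\Lambda[2d]\to\Lambda$ are isomorphisms.

The class of the diagonal is a map $\Delta_*\Lambda\to\Lambda[2d]$. For a bounded complex $\cF$ on $\mathcal T$, it induces a Gysin map
\[
g_\cF\colon R\Gamma_c(X^\an,\Delta^*\cF)\to R\Gamma_c(\mathcal T,\cF)[2d],
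\]
functorial in $\cF$. The class of a point generates the top cohomology with compact support of an open polydisc. By the projection formula, $g_\cF$ is therefore an isomorphism whenever $\cF$ is a pullback by $\pi_1$ or by $\pi_2$.

Put $\cV'=R\pi_{1!}\pi_2^*\cV[2d]$. By Poincar\'e duality, the identity of $\cV'$ corresponds to a map
\[
\alpha\colon\pi_2^*\cV\to\pi_1^*\cV'
\]
such that $R\pi_{1!}(\alpha)[2d]$ is inverse to the trace. Thus $\alpha$ induces an isomorphism on $R\Gamma_c(\mathcal T,-)$. Using the Gysin maps of its source and of its target, we see that $\Delta^*\alpha\colon\cV\to\cV'$ induces an isomorphism
\begin{equation}\label{E:iso}
R\Gamma(\Xb^\an,\jmath_!\cV)\xrightarrow{\ \sim\ }R\Gamma(\Xb^\an,\jmath_!\cV').
\end{equation}
The stalk of $\cV'$ at a geometric point $x$ is $R\Gamma_c(B_x^\circ(h),\cV)[2d]$. So $\jmath_!\cV'$ is supported on the closed subset $Z$, and the target of \eqref{E:iso} is equal to $R\Gamma(\overline U^\an,\jmath_!\cV')$. Hence \eqref{E:iso} factors through $R\Gamma(\overline U^\an,\jmath_!\cV)$.
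\end{proof}

\section{The zeros of the Higgs field}\label{S:affine}

We suppose that we are in Situation~\ref{Sit}. For $\xi\in\fg_0^\vee$ and a subspace $y\subset\fg\otimes C'$, put
\[
v(\xi|y)=\min\{v(\xi(u)):u\in y\cap(\fg_0\otimes\cO_{C'})\}.
\]
A basis of $\bigwedge^d\fg_0$ gives a Pl\"ucker embedding $F\subset\mathbb P^s$. Each $y\in F(C')$ thus has a \emph{reduction}, which is a point of $\mathbb P^s$ over the residue field of $C'$. We first turn \eqref{E:finite} into a statement on approximate zeros.

\begin{lemma}\label{L:null}
There is an integer $a\geqslant1$ with the following property. If $\xi\in\fg_0^\vee$ and if $y_0,\dots,y_w\in F(C')$ have pairwise distinct reductions, then
\[
\min_iv(\xi|y_i)\leqslant a\big(v(\Phi(\xi))+1\big).
\]
\end{lemma}

\begin{proof}
Each $y_i$ has integral coordinates in some standard affine chart of the Grassmannian. Then $v(\xi|y_i)$ is the least valuation of the values of $\xi$ on the $d$ tautological basis vectors of this chart. For $i<j$, some $2\times2$ minor $\mu_{ij}$ in the Pl\"ucker coordinates of $y_i$ and $y_j$ is a unit. There are finitely many choices of charts and minors, so we may fix one.

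Consider the product of $(\fg\otimes C)^\vee$ and the $w+1$ chosen charts of $F$. Let $J$ be the ideal generated by the values of $\xi$ on all the tautological vectors. By \eqref{E:finite}, the function $\Phi\prod_{i<j}\mu_{ij}$ vanishes on the zero locus of $J$. Hence its $b$-th power lies in $J$ for some $b$. The coefficients in such a relation are bounded on integral points. This gives $\min_iv(\xi|y_i)\leqslant b\,v(\Phi(\xi))+c$ for a constant $c$.
\end{proof}

\subsection{Approximation at finite level}\label{S:approx}
The components of $\bigwedge^d\theta$ are sections $x_0,\dots,x_s$ of $\omega\otimes\widehat\cO_{\Xt}$ without common zero. Their values at $\xt$ are the Pl\"ucker coordinates of $y(\xt)$. We define a norm on $\omega$ over $\Xt$ by requiring $\max_j\|x_j\|=1$.

View the $\Xb_n$ as adic spaces over $C$, and let $\xt$ be a point of the quasi-compact space $|\Xt|=\varprojlim|\Xb_n|$. Trivialize $\omega$ near its image. The values $x_j(\xt)$ are Galois invariant elements of the completed algebraic closure of the union of the residue fields at finite level. By the theorem of Ax--Sen--Tate, they lie in the completion of this union. Hence there are sections $x'_j$ of $\omega$, defined near the image of $\xt$ in some $\Xb_n$, such that
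\begin{equation}\label{E:approx}
\|x_j-x_j'\|\leqslant|p|\qquad(0\leqslant j\leqslant s)
\end{equation}
holds at $\xt$. This is an open condition. By quasi-compactness, there are an integer $n_0$ and a finite cover of $\Xb_{n_0}$ by open affinoids, each carrying sections $x'_j$ which satisfy \eqref{E:approx} on its whole inverse image in $\Xt$.

Quasi-compactness also shows that, for a fixed continuous norm on $T_{\Xb}(-\log D)$, the norm of $\theta$ is bounded above and the norm of $\bigwedge^d\theta$ is bounded away from zero. By Cramer's rule, there is a constant $c_0$ such that
\begin{equation}\label{E:cramer}
v(\xi|y(\xt))\geqslant\min_iv\big(\xi(\theta_{\xt}(\partial_i))\big)-c_0
\end{equation}
for all $\xi\in\fg_0^\vee$, all $\xt$, and every orthonormal basis $(\partial_i)$ at the image of $\xt$.

We shall use the following case of Witaszek's theorem \cite[Theorem 1.1]{Wi}. Let $K$ be a finite extension of $\QQ_p$. A line bundle on a projective $\cO_K$-scheme is semiample as soon as its restrictions to the generic fibre and to the special fibre are semiample.

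\begin{lemma}\label{L:Hasse}
Let $\lambda$ be a linear form in $x_0,\dots,x_s$ with coefficients in $\overline\ZZ_p$. There are an integer $b\geqslant1$, a section $\sigma\in H^0(\Xb_{n_0},\omega^b)$ and a compact subset $Z\subset\{\sigma\neq0\}^\an$ which contains the image of every $\xt$ with $\|\lambda(\xt)\|=1$.
\end{lemma}

\begin{proof}
By \eqref{E:approx}, the $x_j'$ generate an invertible $\cO^+$-submodule $\omega^+\subset\omega$ which does not depend on the affinoid, and their classes glue to global sections of $\omega^+/p$. By Raynaud's theory \cite{BL}, these data come from an admissible blow-up of a projective model of $\Xb_{n_0}$. Admissible blow-ups and lattices in $\omega$ are determined by data modulo a power of $p$, so they descend to a finite extension $K$ of $\QQ_p$. We obtain a flat projective $\cO_K$-model $\fX$ of $\Xb_{n_0}$ and a line bundle $\cL$ on $\fX$ extending $\omega$, such that the classes of the $x'_j$ generate $\cL$ on the special fibre. We may assume that $\lambda$ has coefficients in $\cO_K$. It then defines a section $\bar\lambda$ of $\cL$ on the special fibre.

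The bundle $\cL$ is semiample on the generic fibre by \ref{Sit}(3). By Witaszek's theorem it is semiample. So there is a morphism $g\colon\fX\to\fY$ of projective $\cO_K$-schemes, with geometrically connected fibres, such that a power of $\cL$ is the pullback of an ample bundle. On the reduced special fibres, the finite part of the Stein factorization of $g$ is a universal homeomorphism in characteristic $p$. Hence a power of $\bar\lambda$ descends to the reduced special fibre of $\fY$. By Serre's vanishing theorem, a further power lifts to $\fY$.

Let $\sigma\in H^0(\fX,\cL^b)$ be the pullback of this lift. It agrees with $\bar\lambda^b$ on the reduced special fibre. We take for $Z$ the set of points whose specialization lies in $\{\bar\lambda\neq0\}$. This is a finite union of affinoids on which $\sigma$ does not vanish. By \eqref{E:approx}, its inverse image in $\Xt$ is $\{\|\lambda\|=1\}$.
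\end{proof}

\begin{proposition}\label{P:affine}
After replacing $(X,G)$ by $(X_{n_0},G_{n_0})$, the following holds. For every $\xi\in\fg_0^\vee$ with $\Phi(\xi)\neq0$, there are an affine open subset $U^*\subset X^*$ and a compact subset $Z\subset f^{-1}(U^*)^\an$ which contains the image of every $C'$-point $\xt$ above $X$ such that
\begin{equation}\label{E:small}
v(\xi|y(\xt))>a\big(v(\Phi(\xi))+1\big).
\end{equation}
\end{proposition}

\begin{proof}
Choose linear forms $\lambda_1,\dots,\lambda_{sw+1}$ over $\overline\ZZ_p$ such that any $s+1$ of their reductions are linearly independent. Let $(\sigma_i,Z_i)$ be attached to $\lambda_i$ by Lemma~\ref{L:Hasse}, and pull them back to a compactification of $X_{n_0}$ as in Remark~\ref{R:cover}. A power of $\sigma_i$ comes from a section of an ample bundle on $X^*$. So $\{\sigma_i\neq0\}$ is the inverse image of an affine open subset of $X^*$.

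Suppose that none of the $Z_i$ has the required property. Then for each $i$ there is a point $\xt_i$ satisfying \eqref{E:small} with $\|\lambda_i(\xt_i)\|<1$. We may take these points over a common field $C'$. The reduction of $y(\xt_i)$ lies on the $i$-th hyperplane, and no point lies on more than $s$ of the hyperplanes. Hence the $y(\xt_i)$ have at least $w+1$ distinct reductions. This contradicts Lemma~\ref{L:null}.
\end{proof}

\subsection{End of the proof of Theorem~\ref{T:vanishing}}\label{S:end}
We make the replacement of Proposition~\ref{P:affine}, and replace $X'$ by its pullback. For $n$ large, this changes neither $X'_n$ nor $A_n$. We then fix the polydiscs $B_x(h)$ of Section~\ref{S:local}, and put
\[
\delta=\frac1{7a},\qquad j=\lceil m+2\log_2m\rceil,\qquad h=\lceil k/2\rceil+1 .
\]
Let $\xi$ satisfy \eqref{E:regular}. The $A_n$-torsor $X'_n\to X'_m$ and the character $\chi_\xi$ define a local system of rank one on $X'_m$. Let $\cV$ be its direct image on $X$. Then $H^i_c(X,\cV)$ is the eigenspace of $H^i_c(X'_n,\Lambda)$ for $\chi_\xi$ or for $\chi_{-\xi}$, according to conventions. As \eqref{E:regular} is symmetric in $\pm\xi$, it suffices to prove that $H^i_c(X,\cV)=0$ for $i>d$.

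Let $x$ be a $C'$-point of $X$ with $R\Gamma_c(B^\circ_x(j+h),\cV)\neq0$. We claim that, if $n$ is large, some lift $\xt$ of $x$ satisfies \eqref{E:small}.

By Lemma~\ref{L:split}, the cover $X'_m\to X$ is split over $B_x(j)$. So $\cV$ is a direct sum of local systems of rank one there. Each of them is attached to the $\ZZ/p^k$-torsor
\begin{equation}\label{E:torsor}
\pi_1(B_x(j),x)\xrightarrow{\ \rho_{\xt}\ }G_m\longrightarrow\ZZ/p^k,\qquad g\mapsto\xi\big((\rho_{\xt}(g)-1)/p^m\big),
\end{equation}
where $\rho_{\xt}$ is the monodromy representation defined by a lift $\xt$ of $x$. By Lemma~\ref{L:acyclic}, there is a lift for which \eqref{E:torsor} is trivial on $B^\circ_x(j+h)$. Over this polydisc we thus have $\xi(\rho_{\xt}(g)-1)\in p^n\ZZ_p$ for all $g$.

Fix $i$, and map the circle to $B^\circ_x(j+h)$ by $z_i=p^{j+h+1}(T-1)$, the other coordinates being zero. The point $T=1$ goes to $x$, and the vector $T\partial_T$ at this point goes to $p^{j+h+1}\partial/\partial z_i$. We have $n\leqslant2m-5$ as soon as $n\geqslant15$. So Lemma~\ref{L:Higgs} and the functoriality of the Higgs field give
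\[
v\big(\xi(\theta_{\xt}(\partial/\partial z_i))\big)\geqslant n-1-(j+h+1)\geqslant\frac k2-2\log_2n-5 .
\]
Together with \eqref{E:cramer}, this shows that
\[
v(\xi|y(\xt))\geqslant\frac n6-2\log_2n-6-c_0>\frac n7+a\geqslant a\big(v(\Phi(\xi))+1\big)
\]
for all $n$ larger than a constant $n_1$ which depends only on the tower. This proves the claim.

Let $U^*$ and $Z$ be given by Proposition~\ref{P:affine}, and put $\overline U=f^{-1}(U^*)$. By the claim, Proposition~\ref{P:localization} applies. As $f$ is proper, it gives an injection
\[
H^i_c(X,\cV)\hookrightarrow H^i(\overline U,\jmath_!\cV)=H^i\big(U^*,R(f\circ\jmath)_!\cV\big).
\]
Since $f\circ\jmath$ is quasi-finite, $R(f\circ\jmath)_!\cV$ is a constructible sheaf placed in degree $0$. The last group therefore vanishes for $i>d$, by Artin's theorem on the cohomological dimension of affine varieties. \qed

\section{Poincar\'e duality and the growth of torsion}\label{S:duality}

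In this section we prove Theorem~\ref{T:growth}. We write $R=\ZZ[1/p]$. The constants implied by $O(\cdot)$ depend only on $\bG\subset\mathrm{GL}_r$, $S$ and $p$.

\subsection{The tower}
As $S$ has finitely many subsets, we may assume that every prime of $S$ divides $N$. Write $N=p^nN'$ with $p\nmid N'$. Fix a large integer $\nu$, and put
\[
\Gamma_0=\Gamma\Big(p^\nu\prod_{q\in S,\,q\neq p}q\Big),\qquad X=\Gamma_0\backslash\cD,\qquad X'=\Gamma(p^\nu N')\backslash\cD,\qquad Y=\Gamma(N)\backslash\cD .
\]
Let $G=\bG(\QQ_p)\cap(1+p^\nu M_r(\ZZ_p))$. The inclusion $\Gamma_0\subset G$ defines a $G$-torsor on $X$.

For $\nu$ large, $\Gamma_0$ is neat, $G$ maps isomorphically onto an open subgroup $K_p$ of $\bG^\ad(\QQ_p)$, and the image of $\Gamma_0$ lies in a neat level $K^pK_p$ of $\bG^\ad$. Then $X$ is a finite \'etale cover of a component of a Shimura variety for $\bG^\ad$, and our torsor is the pullback of the $K_p$-torsor. By Theorem~\ref{T:input} and Remark~\ref{R:cover}, we are in Situation~\ref{Sit}.

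The cover $X'\to X$ is Galois, with nilpotent group $Q'$ of order prime to $p$. By strong approximation, $Y=X'_n$ for $n\geqslant\nu$, and the Galois group of $Y\to X$ is $Q=Q'\times G/G_n$. The manifold $Y$ is a classifying space for $\Gamma(N)$.

We triangulate the Borel--Serre compactification \cite{BoS} of $X$ in such a way that the closures of its boundary faces are subcomplexes. This lifts to a triangulation of the Borel--Serre compactification $\overline Y$ of $Y$, with $O(I(N))$ simplices which are freely permuted by $Q$. We denote the boundary of $\overline Y$ by $\partial Y$. It is empty in the cocompact case.

The next lemma is a variant of a bound of Gabber \cite{So}.

\begin{lemma}\label{L:Gabber}
Let $K_\bullet$ be a complex of finite free $\ZZ$-modules with given bases, which we declare orthonormal. Assume that the boundary of each basis vector has length at most $\beta$, where $\beta\geqslant1$. Let $e$ be an endomorphism of the complex $K_\bullet\otimes\QQ$ which is an orthogonal projection, and let $b\geqslant1$ be an integer with $b\,eK_\bullet\subset K_\bullet$. Then
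\[
\log|H_i(eK_\bullet)_{\tors}|\leqslant\rk(eK_i)\cdot\log(\beta b).
\]
\end{lemma}

\begin{proof}
Let $L=\partial(eK_{i+1})$, let $t$ be its rank, and let $L'$ be its saturation in $eK_i$. The torsion subgroup is $L'/L$. The lattice $L$ contains $t$ independent vectors of the form $e\partial\sigma$ with $\sigma$ a basis vector, so its covolume is at most $\beta^t$. As $bL'\subset K_i$, the covolume of $L'$ is at least $b^{-t}$.
\end{proof}

We first dispose of the boundary.

\begin{lemma}\label{L:boundary}
For all $i$ and all fields $E$ of characteristic different from $p$, both $\log|H_i(\partial Y,R)_{\tors}|$ and $\dim_EH_i(\partial Y,E)$ are $O(I(N)p^{-n})$.
\end{lemma}

\begin{proof}
An open simplex $\sigma$ of $\partial Y$ lifts to the face $e(P)$ of the bordification of $\cD$, for some proper rational parabolic subgroup $P$. Let $\Gamma_U$ be the intersection of $\Gamma_0$ with the unipotent radical of $P$. Its image in $Q$ is nilpotent. Let $H_\sigma$ be the Sylow $p$-subgroup of this image. It does not depend on the lift, and $H_{g\sigma}=gH_\sigma g^{-1}$ for $g\in Q$. If $\tau$ is a face of $\sigma$, its parabolic subgroup is contained in $P$ and has a larger unipotent radical, so $H_\sigma\subset H_\tau$.

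There are finitely many $\Gamma_0$-conjugacy classes of such $P$. A fixed nontrivial unipotent matrix has order at least $cp^n$ modulo $p^n$, for some $c>0$. Hence $|H_\sigma|\geqslant cp^n$ for a uniform constant $c>0$.

The chains $\sigma-g\sigma$ with $g\in H_\sigma$ span a subcomplex $K'_\bullet$ of the chain complex of $\partial Y$. The quotient is free on the orbits $H_\sigma\sigma$, of which there are $O(I(N)p^{-n})$. The boundary of each basis vector has length at most $2d+1$. By Lemma~\ref{L:Gabber} with $e=1$, it remains to show that $K'_\bullet\otimes R$ is acyclic. It is enough to do so for $K'_\bullet\otimes\FF_\ell$ with $\ell\neq p$.

Filter this complex by the closed boundary faces of $X$. The graded piece attached to $P$ computes the Borel--Moore homology of $(\Gamma_0\cap P)\backslash e(P)$ with coefficients in
\[
V=\ker\big(\FF_\ell[Q]\to\FF_\ell[Q]_{H_\sigma}\big).
\]
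This face is a fibre bundle whose fibre is a compact nilmanifold with fundamental group $\Gamma_U$. As $|H_\sigma|$ is invertible in $\FF_\ell$, we have $V_{H_\sigma}=0$, and so $H_0(\Gamma_U,V)=0$. For a finitely generated module over a finitely generated nilpotent group, the vanishing of $H_0$ implies that of all homology groups \cite{Dw}. Each graded piece is therefore acyclic.
\end{proof}

Let $e$ be the sum of the idempotents of the regular characters of $A_n$. As $\Phi$ is homogeneous, condition \eqref{E:regular} is stable under multiplication of $\xi$ by $\ZZ_p^\times$. Hence $e$ lies in $|A_n|^{-1}\ZZ[A_n]\subset R[A_n]$, and it is fixed by the involution $g\mapsto g^{-1}$.

\begin{proposition}\label{P:integral}
Let $n$ be large. Then $eH_i(Y,R)=0$ for $i<d$. For $i\geqslant d$, the map
\[
eH_i(\partial Y,R)\to eH_i(Y,R)
\]
is injective, its cokernel is torsion-free, and it is bijective if $i>d$. In particular, if $Y$ is compact, then $eH_*(Y,R)$ is free and concentrated in degree $d$.
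\end{proposition}

\begin{proof}
Let $\ell\neq p$. By Theorem~\ref{T:vanishing} and the comparison with singular cohomology, we have $eH^i_c(Y,\FF_\ell)=0$ for $i>d$. Equivalently, $eH_i(\overline Y,\partial Y;\FF_\ell)=0$ for $i>d$. By Poincar\'e duality, $eH_i(Y,\FF_\ell)=0$ for $i<d$.

These statements hold for every maximal ideal $(\ell)$ of $R$, and all the modules involved are finitely generated. The universal coefficient theorem gives $eH_i(Y,R)=0$ for $i<d$. It also shows that $eH_i(\overline Y,\partial Y;R)$ is zero for $i>d$ and torsion-free for $i=d$. We conclude by the long exact sequence of the pair $(\overline Y,\partial Y)$.
\end{proof}

\begin{lemma}\label{L:count}
Put $\eta=\delta/\deg\Phi$. The proportion of the characters of $A_n$ which are not regular is $O(p^{-\eta n})$.
\end{lemma}

\begin{proof}
This proportion is the Haar measure of $\{\xi\in\fg_0^\vee:v(\Phi(\xi))>\delta n\}$. Choose a basis of $\fg_0^\vee$ whose first vector is not a zero of $\Phi$. When the other coordinates are fixed, $\Phi=c\prod_j(\xi_1-\alpha_j)$ with a constant $c\neq0$ independent of them. If $v(\Phi(\xi))>\delta n$, then $v(\xi_1-\alpha_j)>(\delta n-v(c))/\deg\Phi$ for some $j$. These $\xi_1$ form a subset of $\ZZ_p$ of measure $O(p^{-\eta n})$.
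\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{T:growth}]
We split the homology of $Y$ by means of $e$ and $1-e$. By Proposition~\ref{P:integral}, the torsion of $eH_i(Y,R)$ embeds into that of $H_i(\partial Y,R)$ for every $i$, and so does the whole of $eH_i(Y,R)$ into $H_i(\partial Y,R)$ for $i\neq d$. By Lemma~\ref{L:boundary} and universal coefficients, the $e$-part contributes $O(I(N)p^{-n})$ to each of the two estimates.

Let $K_\bullet$ be the chain complex of $\overline Y$. Its terms are free $\ZZ[A_n]$-modules. By Lemma~\ref{L:count}, the complex $(1-e)K_\bullet$ therefore has rank $O(I(N)p^{-\eta n})$. This bounds the dimension of $(1-e)H_i(Y,E)$.

Moreover, $1-e$ is an orthogonal projection, and $|A_n|(1-e)$ preserves $K_\bullet$. Since $\log|A_n|=O(n)$, Lemma~\ref{L:Gabber} gives
\[
\log\big|(1-e)H_i(Y,R)_{\tors}\big|=O\big(n\,I(N)\,p^{-\eta n}\big).
\]
The theorem follows, for any $\varepsilon$ with $0<\varepsilon<\eta$.
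\end{proof}

\end{document}
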